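\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\ar}{\mathbf{a}}
\newcommand{\f}[1]{\mathfrak{#1}}

\begin{document}
\title[Simultaneous non-vanishing of quadratic twists]{Simultaneous non-vanishing of twisted central $L$-values attached to Hilbert modular forms}
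\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle We prove that any two Hilbert newforms of even weight and trivial character over a totally real field have infinitely many common quadratic twists with non-zero central value, unless the root numbers forbid it. This settles the holomorphic case of a conjecture of Anandavardhanan and Prasad. Any number of further forms may be added, under a condition on their Galois representations modulo $2$. The proofs rest on a description of the Fourier coefficients of half-integral weight forms modulo $2$ by traces whose squares are scalars.

\section{Introduction}

Let $\pi_1,\pi_2$ be cuspidal automorphic representations of $\PGL_2$ over a number field $F$. This paper concerns the existence of a quadratic character $\chi$ of $F$ such that
\[
L(1/2,\pi_1\otimes\chi)\,L(1/2,\pi_2\otimes\chi)\neq 0 .
\]

For a single representation, Waldspurger \cite{Wa91} and Friedberg and Hoffstein \cite{FH} showed that the root number is the only obstruction. For two representations the question is a long-standing one, even for holomorphic forms over $\Q$; see \cite[Section 2.1]{CFH}, \cite{HL} and \cite{SS}. Anandavardhanan and Prasad \cite[Conjecture 1.3]{AP} conjectured that if some quadratic character makes both root numbers equal to $1$, then infinitely many quadratic characters, agreeing with it at any given finite set of places, make both central values non-zero.

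The unconditional cases known to us are over $\Q$. For elliptic curves the statement follows from Goldfeld's conjecture, see \cite{Go}. A proof of that conjecture has been announced in \cite{OA}, and its even parity part is also obtained by Burungale and Tian \cite{BT}, using the work of Smith. For eigenforms of level one, Munshi \cite{Mu} proved that one common non-vanishing twist yields infinitely many, and Jin \cite{Ji} has recently exhibited explicit ones; see also \cite{La} for some small levels. The method of Kriz and Nordentoft \cite{KN} likewise propagates a common non-vanishing twist once it is given. On the analytic side, Li \cite{Li} has evaluated the second moment for one form, but the error term there exceeds the main term expected for the mixed moment of two distinct forms.

We prove two results, Theorem \ref{main} and Theorem \ref{main2}. Informally, they say the following. Let $F$ be totally real, and let $\pi_1,\ldots,\pi_r$ come from Hilbert newforms of even weight, trivial character and root number $1$. Then there are an ideal $\f{m}$ and quadratic characters $\chi_{\f{p}}$ of conductor $\f{mp}$, with $\f{p}$ running over a set of primes of positive density, such that
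\[
L(1/2,\pi_1\otimes\chi_{\f{p}})\cdots L(1/2,\pi_r\otimes\chi_{\f{p}})\neq 0 .
\]
Theorem \ref{main} is the case $r=2$. It needs no further hypothesis on the field, the levels or the weights, and it proves the conjecture of \cite{AP} for holomorphic representations over totally real fields. In Theorem \ref{main2} the number $r$ is arbitrary. Two of the forms remain unrestricted, and the others are subject to a condition that we call Property L. It holds, for instance, when their Galois representations modulo $2$ are large, or non-trivial and independent.

The proof begins with an observation of Ono and Skinner \cite{OS}. The theta series is congruent to $1$ modulo $2$, so a form of half-integral weight is congruent to a form of integral weight, and Galois representations become available. We restrict the Fourier expansion to a congruence class before normalizing it, as is also done in \cite{Ji}. We then use the fact that a product of traces is a sum of traces, which is familiar from Bella\"iche's work \cite{Be} on coefficients at primes. In this way each $\pi_i$ yields a non-zero function $\Phi_i$ on the Galois group, such that $\Phi_i(\Fr_{\f{p}})\neq0$ forces the twist by $\chi_{\f{p}}$ not to vanish (Section \ref{sec:arith}).

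The main difficulty is that the supports of these functions might be disjoint. To overcome it we use that the half-integral weight form is a Hecke eigenform, which makes the squares of all our traces scalars. If the representation modulo $2$ is non-trivial, this lets us move along elements of odd order until the supports meet. If it is trivial, we put auxiliary primes into the conductor until the support contains a whole congruence class (Section \ref{sec:two}).

\medskip
\noindent\textbf{Remark:} Holomorphy is essential to the argument, and we prove nothing about Maass forms or about fields with a complex place. We also have not been able to remove Property L when $r\geq3$.

\section{Preliminaries}

Let $F$ be a totally real field with ring of integers $\f{o}$, different $\f{d}$, adele ring $\A$ and set of archimedean places $\ar$. We fix the character $\psi=\psi_{\Q}\circ\mathrm{Tr}$ of $\A/F$ with $\psi_v(x)=e^{2\pi ix}$ for $v\in\ar$. Quadratic characters are allowed to be trivial, and $\chi_\xi$ is the one attached to $F(\sqrt{\xi})$. We write $G_F$ for the absolute Galois group and $G_S$ for its maximal quotient unramified outside a set of places $S$. For a profinite group $G$ we let $G^2$ be the closed subgroup generated by the squares.

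We call a cuspidal automorphic representation $\pi$ of $\PGL_2(\A)$ \emph{holomorphic} if for each $v\in\ar$ the component $\pi_v$ is a discrete series representation, of weight $2m_v\geq2$ say. At an unramified prime $\f{p}$ we denote by $\lambda_\pi(\f{p})$ the sum of the two Satake parameters, in the unitary normalization.

We identify $\C$ with $\overline{\Q}_2$ by a field isomorphism $\iota$, and let $\f{M}$ be the maximal ideal of the valuation ring. The notation $x\sim y$ means $x\in(1+\f{M})y$. Roots of unity of $2$-power order are $\sim1$, and so are square roots of rational numbers with odd numerator and denominator. By \cite{Ta} there is a continuous semisimple representation
\[
\bar\rho_\pi\colon G_F\to\SL_2(\overline{\FF}_2),\qquad \tr\bar\rho_\pi(\Fr_{\f{p}})=\lambda_\pi(\f{p})\bmod\f{M},
\]
where $\f{p}$ is any odd prime at which $\pi$ is unramified. It is unchanged by quadratic twists of $\pi$. By the Brauer--Nesbitt theorem it is trivial if and only if its trace is identically zero.

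Throughout, $S_0$ is a finite set of places containing $\ar$, the primes dividing $2\f{d}$, and primes which generate the class group of $F$. \textbf{All holomorphic representations are assumed to be unramified outside $S_0$.}

\begin{defn}
A \emph{local datum} $(S,\eta)$ consists of a finite set of places $S\supset S_0$ and quadratic characters $\eta_v$ of $F_v^\times$ for $v\in S$, with $\eta_v=1$ for $v\in S_0$. A datum $(S',\eta')$ \emph{refines} $(S,\eta)$ if $S'\supset S$, $\eta'_v=\eta_v$ for $v\in S$, and $\eta'_v$ is unramified for $v\in S'\setminus S$.
\end{defn}

For a square-free ideal $\f{a}$ prime to $S$ we denote by $\chi(\eta,\f{a})$ the quadratic character of $\A^\times/F^\times$, if there is one, which has components $\eta_v$ at $S$ and is ramified outside $S$ exactly at the primes dividing $\f{a}$.

\begin{lem}\label{characters}
Let $(S,\eta)$ be a local datum.
\begin{enumerate}
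\item[(a)] A quadratic character which is trivial at all places of $S_0$ is determined by the set of primes at which it ramifies.
\item[(b)] There is a coset $C(\eta)$ of $G_S^2$ in $G_S$ such that, for $\f{p}\notin S$, the character $\chi(\eta,\f{p})$ exists if and only if $\Fr_{\f{p}}\in C(\eta)$.
\item[(c)] If $\pi$ is holomorphic and $\chi$ is a quadratic character trivial at all places of $S_0$, then $\epsilon(1/2,\pi\otimes\chi)=\epsilon(1/2,\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $\f{o}_S$ of $S$-integers is principal, so that
\[
\A^\times/F^\times=\Big(\prod_{v\in S}F_v^\times\times\prod_{v\notin S}\f{o}_v^\times\Big)\Big/\f{o}_S^\times .
\]
For $v\notin S$ the group $\f{o}_v^\times$ has exactly one character of order $2$. Taking $S=S_0$ gives (a). We also see that $\chi(\eta,\f{p})$ exists if and only if $\big(\frac{a}{\f{p}}\big)=\prod_{v\in S}\eta_v(a)$ for all $a\in\f{o}_S^\times$. Since $G_S/G_S^2=\mathrm{Hom}(\f{o}_S^\times,\pm1)$ by Kummer theory, (b) follows. Finally, for $v\notin S_0$ the local root number of $\pi_v\otimes\chi_v$ is $\chi_v(-1)$, and the product of these signs is $1$.
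\end{proof}

We also write $C(\eta)$ for the inverse image of this coset in $G_F$. If $(S',\eta')$ refines $(S,\eta)$, then $\chi(\eta',\f{a})=\chi(\eta,\f{a})$ whenever the former exists, and $C(\eta')\subset C(\eta)$.

Let $\Mp(\A)$ be the metaplectic double cover of $\SL_2(\A)$. Put $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $d(s)=\diag[s,s^{-1}]$. For each finite idele $s$ we fix a lift of $d(s)$; a different choice would only change signs in what follows. If $f$ is a holomorphic automorphic form on $\Mp(\A)$, of integral or half-integral weight, its right translate by this lift corresponds to a classical Hilbert modular form
\[
f_s(z)=\sum_{\xi}a_f(\xi,s)\,\mathbf{e}(\xi z),\qquad \mathbf{e}(\xi z)=\exp\Big(2\pi i\sum_{v\in\ar}\xi_vz_v\Big).
\]
Here $\xi$ runs over $0$ and the totally positive elements of a lattice in $F$. Clearly $(ff')_s=f_sf'_s$.

We denote by $\theta$ the theta function of weight $1/2$ built from the characteristic functions of the rings $\f{o}_v$. It is fixed by $\SL_2(\f{o}_v)$ for $v\notin S_0$. At every finite place the inverse image of $d(\f{o}_v^\times)$ acts on it by eighth roots of unity. If $s$ is a unit at the primes above $2$, then
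\begin{equation}\label{eq:theta}
\theta_s(z)=c_s\sum_{x\in s^{-1}\f{o}}\mathbf{e}(x^2z),\qquad c_s\sim1,
\end{equation}
because $c_s$ is $|s|^{1/2}$ times an eighth root of unity.

\section{Central values and Galois representations}

This section collects the known theorems on which we rely.

\subsection{Central values}
A linear form $\ell$ on a representation of $\Mp(F_v)$ or $\Mp(\A)$ is said to be \emph{of type $\xi$} if $\ell(n(b)f)=\psi(\xi b)\ell(f)$ for all $b$ and $f$. A representation is \emph{$\xi$-generic} if it has a non-zero form of type $\xi$. For irreducible genuine local representations and $\xi\neq0$ such a form is unique up to a scalar.

\begin{thm}[Waldspurger, \cite{Wa80,Wa91}]\label{Waldspurger}
Let $\pi$ be holomorphic of weight $(2m_v)$, with $\epsilon(1/2,\pi)=1$. There is an irreducible genuine cuspidal representation $\sigma=\otimes\sigma_v$ of $\Mp(\A)$ with the following properties.
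\begin{enumerate}
\item[(a)] Every $\sigma_v$ is $1$-generic. For $v\in\ar$ it is the holomorphic discrete series representation of weight $m_v+1/2$.
\item[(b)] For $v\notin S_0$, $\sigma_v$ is the irreducible unramified principal series representation with the Satake parameters of $\pi_v$. It is $\xi$-generic for every $\xi\in F_v^\times$.
\item[(c)] For $\xi\in F^\times$, the $\xi$-th Fourier coefficient is non-zero on $\sigma$ if and only if every $\sigma_v$ is $\xi$-generic and $L(1/2,\pi\otimes\chi_\xi)\neq0$.
\end{enumerate}
\end{thm}

Let $g\in\sigma$ be holomorphic and spherical at a prime $\f{p}\notin S_0$ of norm $q$, with uniformizer $\varpi$. Put $e=\ord_{\f{p}}(\xi s^2)$ and suppose that $e\geq0$. By (b) and the usual formula for the Hecke operator of $d(\varpi)$ (see \cite[Section 5]{Sh}),
\begin{equation}\label{eq:hecke}
q\lambda_\pi(\f{p})\,a_g(\xi,s)=\zeta_1q^2a_g(\xi,s\varpi)+\zeta_2q^{1/2}\delta_{e,0}\,a_g(\xi,s)+\zeta_3a_g(\xi,s\varpi^{-1}),
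\end{equation}
where the $\zeta_i$ are eighth roots of unity. The middle term comes from a quadratic Gauss sum, which vanishes when $e>0$.

\begin{thm}[Theorem B, \cite{FH}]\label{FH}
Let $\pi$ be a cuspidal representation of $\PGL_2(\A)$, $S$ a finite set of places, and $\chi_0$ a quadratic character with $\epsilon(1/2,\pi\otimes\chi_0)=1$. Then $L(1/2,\pi\otimes\chi)\neq0$ for infinitely many quadratic characters $\chi$ which agree with $\chi_0$ at all places of $S$.
\end{thm}

\subsection{Galois representations}
The form $g\theta$ has weight $(m_v+1)$, and these integers need not all have the same parity. To deal with such weights we pass to CM fields, following Blasius and Rogawski \cite{BR}.

\begin{thm}[Theorem 2.1.1, \cite{BLGGT}]\label{Galois}
Let $L/F$ be a totally imaginary quadratic extension with conjugation $c$, and $\Pi$ a cuspidal representation of $\GL_2(\A_L)$ such that $\Pi\otimes|\det|^{1/2}$ is regular algebraic. Assume that $\Pi^c\cong\Pi^\vee\otimes(\mu\circ N_{L/F})$, where $\mu$ is a Hecke character of finite order and $\mu_v(-1)$ is independent of $v\in\ar$. Then there is a continuous semisimple $\rho\colon G_L\to\GL_2(\overline{\Q}_2)$ with the following property: at every odd prime where $\Pi$ is unramified, $\rho$ is unramified and its Frobenius eigenvalues are the Satake parameters of $\Pi$.
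\end{thm}

\begin{lem}[\cite{So}]\label{patching}
Let $\mathcal{L}$ consist of all but finitely many of the totally imaginary quadratic extensions of $F$. For $L\in\mathcal{L}$ let $r_L\colon G_L\to\GL_n(\overline{\Q}_2)$ be continuous and semisimple. Assume that $r_L^c\cong r_L$, and that $r_L$ and $r_{L'}$ have isomorphic restrictions to $G_{LL'}$ for all $L,L'$. Then there is a continuous representation of $G_F$ whose restriction to each $G_L$ is isomorphic to $r_L$.
\end{lem}

\section{Arithmetic properties of forms of half-integral weight}\label{sec:arith}

\begin{defn}
Let $G$ be a profinite group, $\FF$ a finite field of characteristic $2$, and $A\neq0$ a finite-dimensional commutative $\FF$-algebra. A \emph{trace} is a locally constant function $t\colon G\to A$ such that $t(1)=0$, $t(xy)=t(yx)$ and
\begin{equation}\label{eq:trace}
t(x)t(y)=t(xy)+t(xy^{-1})\qquad(x,y\in G).
\end{equation}
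We call $(A,t)$ a \emph{trace algebra} if, in addition, the values of $t$ generate $A$ and $t(x)^2\in\FF$ for all $x\in G$.
\end{defn}

Thus a trace is a two-dimensional pseudo-representation of determinant $1$, as in \cite{Ch}. We first attach traces to forms of integral weight. The use of tensor products for weights of mixed parity goes back to Patrikis \cite{Pa}.

\begin{prop}\label{Hecke algebra}
Let $S\supset S_0$ be finite, and let $\pi'_1,\ldots,\pi'_J$ be cuspidal representations of $\GL_2(\A)$, unramified outside $S$. Assume that they have the same central character $\omega$, of $2$-power order, and that at each $v\in\ar$ they are discrete series representations of the same weight $k_v\geq2$. Then the numbers $\lambda_j(\f{p}):=\lambda_{\pi'_j}(\f{p})$, $\f{p}\notin S$, lie in the ring of integers $O$ of a finite extension of $\Q_2$.

Take $O$ large enough, with residue field $\FF$, and let $\TT\subset O^J$ be the $O$-algebra generated by the elements $T_{\f{p}}=(\lambda_j(\f{p}))_j$. Then there is a trace $t\colon G_S\to\TT\otimes_O\FF$ with $t(\Fr_{\f{p}})=T_{\f{p}}$ for all $\f{p}\notin S$.
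\end{prop}

\begin{proof}
Let $L/F$ be a totally imaginary quadratic extension to which every $\pi'_j$ has cuspidal base change; this excludes finitely many $L$. The totally positive units of $F$ have finite index in the units of $L$. Hence there is a unitary Hecke character $\vartheta$ of $L$ with archimedean components $(z/|z|)^{k_v-1}$. After a twist of finite order we may assume it unramified above any given prime of $F$.

Let $\Pi_j$ be the base change of $\pi'_j$, twisted by $\vartheta$. Its archimedean parameters are $(z/\bar z)^{k_v-1}\oplus1$. It satisfies the duality condition of Theorem \ref{Galois} with $\mu=\omega\vartheta|_{\A^\times}$, and $\mu_v(-1)=-1$ for all $v\in\ar$. We obtain representations $\rho_j$ of $G_L$, with a common determinant $\delta$.

The Frobenius eigenvalues of $\rho_i\otimes\rho_j^\vee$ do not involve $\vartheta$. By the Chebotarev density theorem these representations satisfy the hypotheses of Lemma \ref{patching} as $L$ varies, so they come from a representation $r_{ij}$ of $G_F$. Given $\f{p}\notin S$, choose $L$ split at $\f{p}$ and $\vartheta$ unramified above $\f{p}$. We find that $r_{ij}$ is unramified at $\f{p}$ and that
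\[
\tr r_{ij}(\Fr_{\f{p}})=\omega(\f{p})^{-1}\lambda_i(\f{p})\lambda_j(\f{p}).
\]
Taking $i=j$, we see that the $\lambda_j(\f{p})^2$ are integers of a fixed $2$-adic field. Such a field has only finitely many quadratic extensions, and the first claim follows. We enlarge $O$ so that it contains the square roots of the values of $\omega$.

The map $u\mapsto(u_iu_j)_{i,j}$ is a continuous injection of the compact space $\TT/\{\pm1\}$ into the space of matrices. It is therefore a homeomorphism onto a closed set. The continuous function $x\mapsto(\tr r_{ij}(x))_{i,j}$ sends $\Fr_{\f{p}}$ to the image of $\pm\omega(\f{p})^{-1/2}T_{\f{p}}$, so it defines a continuous class function $u\colon G_S\to\TT/\{\pm1\}$. Since $-1=1$ in $\TT\otimes\FF$, the reduction of $u$ is a well-defined locally constant function $t$. It satisfies $t(\Fr_{\f{p}})=T_{\f{p}}$.

For $x\in G_L$ we have $u(x)=\pm\delta(x)^{-1/2}(\tr\rho_j(x))_j$. Hence $u(1)=\pm2$, and the Cayley--Hamilton theorem gives $u(x)u(y)=\pm u(xy)\pm u(xy^{-1})$ for $x,y\in G_L$. Thus \eqref{eq:trace} holds on $G_L$. But $t$ factors through a finite quotient of $G_F$, and we may choose $L$ so that $G_L$ maps onto this quotient.
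\end{proof}

The next theorem translates the non-vanishing of central values into a statement about trace algebras.

\begin{thm}\label{structure}
Let $\pi$ be holomorphic, with $\epsilon(1/2,\pi)=1$. Every local datum has a refinement $(S,\eta)$ for which there exist a trace algebra $(A,t)$ on $G_S$, over a finite field $\FF\subset\overline{\FF}_2$, and a linear form $\varphi\colon A\to\FF$ with the following properties.
\begin{enumerate}
\item[(a)] $t(x)^2=\tr\bar\rho_\pi(x)$ for all $x\in G_S$.
\item[(b)] If $\f{p}_1,\ldots,\f{p}_n\notin S$ are distinct and $\varphi\big(t(\Fr_{\f{p}_1})\cdots t(\Fr_{\f{p}_n})\big)\neq0$, then $\chi=\chi(\eta,\f{p}_1\cdots\f{p}_n)$ exists and $L(1/2,\pi\otimes\chi)\neq0$.
\item[(c)] The function $\varphi\circ t$ is not identically zero, and it vanishes outside $C(\eta)$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: the refinement.} Let $\sigma$ be as in Theorem \ref{Waldspurger}. The centre of $\Mp(\A)$ acts on $\sigma$ and on $\theta$ by genuine characters. Their product is a character $\omega_0$ of the compact group $\big(\prod_v\{\pm1\}\big)/\{\pm1\}$. As $F$ is totally real, the identity component of $\A^\times/F^\times$ is torsion-free, so this compact group embeds into $G_F^{\mathrm{ab}}$. Hence $\omega_0$ extends to a Hecke character $\omega$ of finite order. Replacing $\omega$ by its $2$-primary part, we may assume that its order is a power of $2$.

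Refine the given datum so that $\omega$ is unramified outside $S$. By Lemma \ref{characters}(a), there is at most one character $\chi(\eta,\f{o})$. If it exists, add one more prime to $S$ and prescribe there the unramified quadratic character which differs from its component. We may thus assume that
\begin{equation}\label{eq:noone}
\chi(\eta,\f{o})\ \text{does not exist.}
\end{equation}

Let $S_f=S\setminus\ar$. For $v\in S_f$ choose $y_v\in F_v^\times$ such that $\eta_v$ is attached to $F_v(\sqrt{y_v})$, with $y_v=1$ for $v\in S_0$. Call a pair $(\xi,s)$ \emph{admissible} if $\xi\in F$ is totally positive, $s$ is a finite idele, and
\[
\xi\in y_v(\f{o}_v^\times)^2,\qquad s_v\in\f{o}_v^\times\qquad\text{for all }v\in S_f .
\]
To such a pair we attach the fractional ideal $\f{a}(\xi,s)=\prod_{\f{p}\notin S}\f{p}^{\ord_{\f{p}}(\xi s^2)}$. If this ideal is integral and square-free, then $\chi_\xi=\chi(\eta,\f{a}(\xi,s))$.

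\medskip
\emph{Step 2: the form $g$.} Fix $v\in S_f$, and let $D_v$ be the inverse image of $d(\f{o}_v^\times)$ in $\Mp(F_v)$. It is a compact abelian group containing the centre. Extend the central character of $\sigma_v$ to a character $\nu$ of $D_v$ of $2$-power order. By Theorem \ref{Waldspurger}(a) and (b) there are a form $\ell_0$ of type $y_v$ on $\sigma_v$ and a vector $f$ with $\ell_0(f)\neq0$. Choose an open subgroup $V\subset\f{o}_v^\times$ so small that the inverse image of $d(\pm V)$ acts on $f$ by $\nu$, and put $U=\{y_vu^2:u\in V\}$.

Integrating $n(b)f$ against the Fourier transform of the characteristic function $\mathbf{1}_U$, we obtain a vector $f'$ such that $\ell(f')=\mathbf{1}_U(\xi)\ell(f)$ for every $\xi$ and every $\ell$ of type $\xi$. Put
\[
f_v=\int_{D_v}\nu(\tilde u)^{-1}\,\tilde uf'\,d\tilde u .
\]
If $\tilde u$ lies above $d(u)$ and $\ell$ is of type $\xi$, then $\ell\circ\tilde u$ is of type $\xi u^2$. Therefore
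\[
\ell(f_v)=\int_{D_v}\nu(\tilde u)^{-1}\mathbf{1}_U(\xi u^2)\,\ell(\tilde uf)\,d\tilde u .
\]
This vanishes unless $\xi\in y_v(\f{o}_v^\times)^2$, and for $\ell=\ell_0$ it is a positive multiple of $\ell_0(f)$. Since $D_v$ acts on $f_v$ by $\nu$, it follows that $\ell(f_v)\neq0$ for every non-zero $\ell$ whose type lies in $y_v(\f{o}_v^\times)^2$.

Let $g\in\sigma$ be the tensor product of these vectors $f_v$, the lowest weight vectors at $\ar$, and the spherical vectors outside $S$. If $s$ is a unit at $S_f$, then $a_g(\xi,s)=0$ unless $(\xi,s)$ is admissible. By Theorem \ref{Waldspurger}(c),
\begin{equation}\label{eq:implies}
a_g(\xi,s)\neq0\quad\Longrightarrow\quad L(1/2,\pi\otimes\chi_\xi)\neq0 .
\end{equation}

Moreover $a_g(\xi,s)\neq0$ for some admissible pair. Indeed, by weak approximation, Lemma \ref{characters}(c) and Theorem \ref{FH}, there is a $\xi$ such that $\chi_\xi$ has components $\eta_v$ at $S$ and $L(1/2,\pi\otimes\chi_\xi)\neq0$. Multiplying $\xi$ by a square, we may assume that $\xi\in y_v(\f{o}_v^\times)^2$ for $v\in S_f$. The $\xi$-th Fourier coefficient is non-zero on $\sigma$ and is a product of local forms. These are non-zero on our vectors at $S$. Outside $S$ they are non-zero on a suitable diagonal translate of the spherical vector, by the Iwasawa decomposition.

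\medskip
\emph{Step 3: passage to $\GL_2$.} The product $h=g\theta$ is a holomorphic cusp form on $\SL_2(\A)$ of weight $k=(m_v+1)$ and central character $\omega_0$. It is spherical outside $S$, and for $v\in S_f$ the group $d(\f{o}_v^\times)$ acts on it by a character of $2$-power order. We extend it to $\GL_2$ in the manner of \cite{LL}. Let $K=\prod_{v\notin S}\GL_2(\f{o}_v)$ and put
\[
H(\gamma zxu)=\omega(z)h(x)\qquad\big(\gamma\in\GL_2(F),\ z\in\A^\times,\ x\in\SL_2(\A),\ u\in K\big).
\]
These products form the open subgroup on which the determinant lies in $F^\times(\A^\times)^2\det K$. Outside it we put $H=0$.

To see that $H$ is well defined, suppose that $\gamma zxu=x'\in\SL_2(\A)$. Then $\det\gamma$ is a square at all places of $S$ and has even valuation elsewhere. By Lemma \ref{characters}(a) it is a square in $F$, so after moving a scalar from $\gamma$ to $z$ we may assume that $\det\gamma=1$. Then $z_v=\pm1$ for $v\in S$, and $z_vu_v\in\SL_2(\f{o}_v)$ for $v\notin S$. Hence $h(x')=h(xzu)=\omega(z)h(x)$, as required.

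Thus $H$ is a holomorphic cusp form of weight $k$ and central character $\omega$, fixed by $K$. It lies in a finite sum of representations $\pi'_1,\ldots,\pi'_J$ as in Proposition \ref{Hecke algebra}. Let $W$ be its $\psi$-Whittaker function. Let $y$ be an idele with components $1$ at $\ar$ and $y_v$ at $v\in S_f$, and let $\f{a}$ be the ideal that it defines outside $S$. There are constants $w_j$, independent of $y$, such that
\[
W(\diag[y,1])=e^{-2\pi[F:\Q]}N(\f{a})^{-1/2}\Lambda(\f{a}),\qquad\Lambda(\f{a})=\sum_jw_j\lambda_j(\f{a}).
\]
Here $\lambda_j$ is multiplicative, vanishes on non-integral ideals, and satisfies
\begin{equation}\label{eq:recursion}
\lambda_j(\f{p})\lambda_j(\f{p}^e)=\lambda_j(\f{p}^{e+1})+\omega(\f{p})\lambda_j(\f{p}^{e-1})\qquad(e\geq0).
\end{equation}

If $\Lambda(\f{a})\neq0$, then $y=\xi s^2u$ with $\xi\in F^\times$, $s\in\A^\times$ and $u\in\det K$. Changing $\xi$ by a square, we can make $s$ a unit at $S_f$. Hence
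\begin{equation}\label{eq:support}
\Lambda(\f{a})=0\quad\text{unless $\f{a}$ is attached to an admissible pair.}
\end{equation}
Conversely, let $(\xi,s)$ be admissible. Multiplying $s$ by units at $S_f$ changes $a_h(\xi,s)$ by a factor $\sim1$, so we may assume that $\xi s_v^2=y_v$ there. Extend $s$ to an idele by $s_v=\xi_v^{-1/2}$ for $v\in\ar$, and put $y=\xi s^2$. Since $\diag[y,1]=\diag[\xi,1]\cdot s\cdot d(s)$, the value $W(\diag[y,1])$ is $\omega(s)$ times the $\xi$-th Fourier coefficient of $h$ at $d(s)$. This gives
\begin{equation}\label{eq:ah}
a_h(\xi,s)\sim\xi^{k/2}\Lambda(\f{a}(\xi,s)),\qquad\xi^{k/2}:=\prod_{v\in\ar}\xi_v^{k_v/2}.
\end{equation}
The factor $\xi^{k/2}$ is a $2$-adic unit, because $\xi$ is a unit at all primes above $2$.

\medskip
\emph{Step 4: reduction.} By \eqref{eq:theta}, for an admissible pair we have
\begin{equation}\label{eq:product}
c_s^{-1}a_h(\xi,s)=a_g(\xi,s)+2\sum_{x}a_g(\xi-x^2,s),
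\end{equation}
where $x$ runs over the non-zero elements of $s^{-1}\f{o}$ up to sign. Only admissible pairs $(\xi-x^2,s)$ contribute, and $\xi-x^2$ has smaller trace than $\xi$. Take an admissible pair with $a_g(\xi,s)\neq0$ and with $\xi$ of least trace for this $s$. Then $a_h(\xi,s)\neq0$, and so $\Lambda\neq0$.

Let $O$ and $\TT$ be as in Proposition \ref{Hecke algebra}, with the $w_j$ in the fraction field of $O$. The finitely generated $O$-module $\TT$ is spanned by the elements $T_{\f{a}}=(\lambda_j(\f{a}))_j$, and $T_{\f{a}}\mapsto\Lambda(\f{a})$ is a non-zero linear form on it. We rescale $g$ so that the image of this form is $O$. Its reduction is a non-zero linear form $\varphi$ on $\TT\otimes\FF$.

Now \eqref{eq:ah}, \eqref{eq:product} and induction on the trace of $\xi$ show that $a_g(\xi,s)$ is integral for all admissible pairs. Using \eqref{eq:product} once more, we get
\begin{equation}\label{eq:congruence}
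a_g(\xi,s)\equiv\xi^{k/2}\varphi(T_{\f{a}(\xi,s)})\pmod{\f{M}} .
\end{equation}
Let $A$ be the quotient of $\TT\otimes\FF$ by the largest ideal contained in $\ker\varphi$, and let $t\colon G_S\to A$ be the trace given by Proposition \ref{Hecke algebra}. Assertion (b) follows from \eqref{eq:support}, \eqref{eq:congruence} and \eqref{eq:implies}.

\medskip
\emph{Step 5: the Hecke relation.} Let $\f{p}\notin S$, and let $\f{a}$ be an integral ideal prime to $S$. Put $e=\ord_{\f{p}}\f{a}$. Applying \eqref{eq:recursion} twice, we find that in $\TT\otimes\FF$
\[
T_{\f{p}}^2T_{\f{a}}=T_{\f{ap}^2}+\delta_{e,0}T_{\f{a}}+T_{\f{ap}^{-2}} .
\]
If $\f{a}$ is attached to an admissible pair, we compare this with the reduction of \eqref{eq:hecke} by means of \eqref{eq:congruence}, and obtain
\[
\varphi\big((T_{\f{p}}^2-\lambda_\pi(\f{p}))T_{\f{a}}\big)=0 .
\]
For all other $\f{a}$ the same holds by \eqref{eq:support}. Hence $T_{\f{p}}^2=\lambda_\pi(\f{p})$ in $A$. This proves (a) and shows that $(A,t)$ is a trace algebra.

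Finally, by \eqref{eq:trace} the algebra $A$ is spanned by $1$ and the values of $t$. We have $\varphi\neq0$, whereas $\varphi(1)=0$ by \eqref{eq:noone} and \eqref{eq:support}. So $\varphi\circ t\neq0$. The rest of (c) follows from (b) with $n=1$ and Lemma \ref{characters}(b).
\end{proof}

Our first main result reads as follows.

\begin{thm}\label{main}
Let $\pi_1,\pi_2$ be holomorphic cuspidal representations of $\PGL_2(\A)$, let $T$ be a finite set of places, and let $\chi_0$ be a quadratic character such that
\[
\epsilon(1/2,\pi_1\otimes\chi_0)=\epsilon(1/2,\pi_2\otimes\chi_0)=1 .
\]
Then there are a square-free ideal $\f{m}$, a set $\mathcal{P}$ of primes of positive density, and for each $\f{p}\in\mathcal{P}$ a quadratic character $\chi_{\f{p}}$ of conductor $\f{mp}$, trivial at all places of $T$, such that
\[
L(1/2,\pi_1\otimes\chi_0\chi_{\f{p}})\,L(1/2,\pi_2\otimes\chi_0\chi_{\f{p}})\neq0 .
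\]
If $\bar\rho_{\pi_1}$ or $\bar\rho_{\pi_2}$ is non-trivial for some choice of $\iota$, one may take $\f{m}=\f{o}$.
\end{thm}

In particular there are $\gg X/\log X$ such twists with conductor of norm at most $X$. The proof, which closes the next section, requires some facts about trace algebras.

\section{Trace algebras and non-vanishing for two forms}\label{sec:two}

Let $(A,t)$ be a trace algebra over $\FF$ on a finite group $G$. Squaring is additive in $A$, so $a^2\in\FF$ for every $a\in A$. We write $\bar a$ for the square root of $a^2$ in $\FF$. The map $a\mapsto\bar a$ is a homomorphism with nilpotent kernel, and $a$ is a unit when $\bar a\neq0$. By \eqref{eq:trace} we have $t(x^2)=t(x)^2$. An element of odd order is a square, so
\begin{equation}\label{eq:odd}
t(y)\in\FF\quad\text{if $y$ has odd order.}
\end{equation}

Extend $t$ linearly to $A[G]$, and let $R$ be the quotient of $A[G]$ by the two-sided ideal $\{b:t(bx)=0\text{ for all }x\in G\}$. Then $t$ is defined on $R$, and \eqref{eq:trace} says that in $R$
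\begin{equation}\label{eq:CH}
x^{-1}=x+t(x),\qquad x^2=t(x)x+1\qquad(x\in G).
\end{equation}

By a \emph{coefficient} of $t$ we mean a function $\varphi\circ t$ on $G$, where $\varphi\colon A\to\FF$ is linear. For $y$ of odd order we put $w_t(y)=0$ if $t(y)=0$. Otherwise we put $w_t(y)=1/n$, where $n$ is the order of a root of $X^2+t(y)X+1$ in $\overline{\FF}_2^\times$. This order is odd and greater than $1$, so that always $w_t(y)\leq1/3$.

\begin{lem}\label{domain}
For $1\leq i\leq r$ let $\Phi_i$ be a coefficient of a trace algebra $(A_i,t_i)$ on $G$. Let $N$ be the normal subgroup generated by the elements $y$ of odd order with $\sum_iw_{t_i}(y)<1$. If no $\Phi_i$ vanishes identically on a coset $xN$, then there is a point of $xN$ at which all the $\Phi_i$ are non-zero.
\end{lem}

\begin{proof}
Let $y$ have odd order $m$, let $a,b\in G$, and put $u_j=\Phi_i(ay^jb)$. This sequence has period $m$, and $u_{j+1}+u_{j-1}=t_i(y)u_j$ by \eqref{eq:trace} and \eqref{eq:odd}. If $t_i(y)=0$, it also has period $2$ and is constant. Otherwise $u_j=\alpha\lambda^j+\beta\lambda^{-j}$, with $\lambda$ of odd order $1/w_{t_i}(y)$. In both cases, a sequence which is not identically zero vanishes for a proportion at most $w_{t_i}(y)$ of the integers $j$.

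For each $i$, write a point of $xN$ at which $\Phi_i\neq0$ as $x$ times a word in the given generators of $N$. Concatenating these words, we get generators $y_1,\ldots,y_n$ such that every $\Phi_i$ is non-zero at some point $xy_1^{j_1}\cdots y_n^{j_n}$. For each $i$ fix such a point and let $j_1$ vary. A proportion at most $w_{t_i}(y_1)$ of the values of $j_1$ makes $\Phi_i$ vanish. These proportions sum to less than $1$, so one value of $j_1$ serves for all $i$. Fix this value and treat $j_2,\ldots,j_n$ in turn in the same way.
\end{proof}

The supports in Theorem \ref{structure} are controlled only modulo squares. The next lemma shows that this is enough for Lemma \ref{domain} to apply.

\begin{lem}\label{squares}
Let $N$ be a normal subgroup of $G$ containing an element $y$ of odd order with $t(y)\neq0$. A coefficient of $t$ which vanishes on a coset $x_0N$ also vanishes on $x_0G^2$.
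\end{lem}

\begin{proof}
The $\FF$-span $B$ of $N$ in $R$ is a subalgebra, so it suffices to prove that $x^2\in B$ for every $x\in G$. Expanding $t(xy)=xy+y^{-1}x^{-1}$ by \eqref{eq:CH}, we get
\[
xy+yx=t(x)y+t(y)x+t(xy)+t(x)t(y).
\]
Therefore $B$ contains
\begin{align*}
xyx^{-1}+x^{-1}yx&=t(x)(xy+yx)\\
&=t(x)^2y+t(y)(x^2+1)+t(x)t(xy)+t(x)^2t(y).
\end{align*}
As $t(x)^2\in\FF$ and $t(y)\in\FF^\times$, it remains to show that $t(x)t(xy)\in B$.

The commutator $c=xy(yx)^{-1}$ lies in $N$, so $t(c)=c+c^{-1}\in B$. On the other hand $c=xy^2x+t(xy)xy$ by \eqref{eq:CH}, whence
\[
t(c)=t(x^2y^2)+t(xy)^2=t(x)t(y)t(xy)+t(x)^2+t(y)^2+t(xy)^2 .
\]
The last three terms lie in $\FF$, and the claim follows.
\end{proof}

Lemma \ref{squares} says nothing when $\bar t=0$. In that case we change the linear form instead. We include the case $\bar t\neq0$, which will be used in Section \ref{sec:many}. Put $Z=\{z\in G:\bar t(z)=0\}$, and let $\Sigma=G$ if $Z=G$, and $\Sigma=G\setminus Z$ otherwise.

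\begin{lem}\label{rigid}
Let $\varphi\colon A\to\FF$ be linear, with $\varphi\circ t\neq0$. There are elements $z_1,\ldots,z_n\in Z$, with $n\geq0$, and $x_0\in\Sigma$ such that
\[
\varphi\big(t(z_1)\cdots t(z_n)t(x)\big)\neq0\qquad\text{for all }x\in x_0G^2\cap\Sigma .
\]
\end{lem}

\begin{proof}
The ideal $I$ generated by $t(Z)$ is nilpotent. Hence we can choose $z_1,\ldots,z_n\in Z$, with $n$ maximal, such that the form $\varphi'(a)=\varphi(t(z_1)\cdots t(z_n)a)$ is non-zero at some $t(x_0)$. By maximality, $\varphi'(t(z)t(x))=0$ for all $z\in Z$ and $x\in G$.

If $Z=G$, the identity $t(xz^2)=t(x)+t(z)t(xz)$ shows that $\varphi'\circ t$ is constant on the cosets of $G^2$, and we are done.

Suppose that $Z\neq G$. The span of $t(G)$ is an ideal containing a unit, so it equals $A$. Thus $\varphi'$ vanishes on $I$, and $x_0\in\Sigma$. We replace $A$ by $A/I$ and form $R$ for the new trace algebra. Now $t(z)=0$, and hence $z^2=1$ in $R$, for all $z\in Z$. The map $A\to R$ is injective, because $t(ax_0)=at(x_0)$ and $t(x_0)$ is a unit. Let $G'$ be the image of $G$ in $R^\times$.

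Let $x\in\Sigma$. In $R$ the element $x^2$ satisfies the separable polynomial $X^2+t(x)^2X+1\in\FF[X]$, so it has odd order. Let $x'\in G'$ be its square root of odd order. Then $t(x')\in\FF$ and $t(x')^2=t(x)^2$, that is, $t(x')=\bar t(x)$. From $t(x)x=x^2+1=\bar t(x)x'$ we obtain
\[
x=u(x)x',\qquad u(x):=\bar t(x)/t(x).
\]
Here $u(x)$ is a central element of $G'$ with $u(x)^2=1$, and $x'\neq1$.

It follows that the elements of $2$-power order in $G'$ come from $Z$. Hence a Sylow $2$-subgroup $P$ of $G'$ is elementary abelian. The transfer $G'\to P$ kills $x'$, and it sends the central element $u(x)$ to $u(x)^{[G':P]}=u(x)$. So $u(x)$ is the transfer of $x$, and depends only on $xG^2$. For $x\in x_0G^2\cap\Sigma$ we conclude that $t(x)\in\FF^\times t(x_0)$, and therefore $\varphi'(t(x))\neq0$.
\end{proof}

For a holomorphic $\pi$ we put $\Sigma(\pi)=G_F$ if $\bar\rho_\pi$ is trivial, and $\Sigma(\pi)=\{x\in G_F:\tr\bar\rho_\pi(x)\neq0\}$ otherwise.

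\begin{prop}\label{family}
Let $\pi$ be holomorphic, with $\epsilon(1/2,\pi)=1$. There is a local datum $(S_1,\eta_1)$ such that $C(\eta_1)\cap\Sigma(\pi)$ is not empty, and
\[
L(1/2,\pi\otimes\chi(\eta_1,\f{p}))\neq0
\]
for every $\f{p}\notin S_1$ with $\Fr_{\f{p}}\in C(\eta_1)\cap\Sigma(\pi)$.
\end{prop}

\begin{proof}
Apply Theorem \ref{structure} to the datum $(S_0,1)$, obtaining $(S,\eta)$, $t$ and $\varphi$. Apply Lemma \ref{rigid} to a finite quotient $G$ of $G_S$ through which $t$ factors. Choose distinct primes $\f{q}_1,\ldots,\f{q}_n,\f{p}_0\notin S$ with Frobenius elements $z_1,\ldots,z_n,x_0$ in $G$, and put $\f{m}=\f{q}_1\cdots\f{q}_n$. By Theorem \ref{structure}(b) the character $\chi(\eta,\f{mp}_0)$ exists. Let $S_1=S\cup\{\f{q}_1,\ldots,\f{q}_n\}$, and let $\eta_1$ consist of the components of this character at $S_1$. Then $\Fr_{\f{p}_0}\in C(\eta_1)\cap\Sigma(\pi)$.

If $\f{p}$ is as in the statement, the image of $\Fr_{\f{p}}$ in $G$ lies in $x_0G^2\cap\Sigma$. Hence $\chi(\eta,\f{mp})$ exists and gives a non-zero central value. It equals $\chi(\eta_1,\f{p})$ by Lemma \ref{characters}(a).
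\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $\pi_i$ by $\pi_i\otimes\chi_0$, we may assume that $\chi_0=1$. We choose $S_0\supset T$.

Suppose first that $\bar\rho_{\pi_1}$ is trivial. Take $(S_1,\eta_1)$ from Proposition \ref{family} for $\pi_1$. Apply Theorem \ref{structure} to $\pi_2$ and this datum, obtaining a refinement $(S_2,\eta_2)$ and a non-zero function $\Phi_2=\varphi_2\circ t_2$ supported on $C(\eta_2)\subset C(\eta_1)$. The primes with $\Phi_2(\Fr_{\f{p}})\neq0$ have positive density by the Chebotarev theorem. For each of them, both central values are non-zero at $\chi_{\f{p}}=\chi(\eta_2,\f{p})=\chi(\eta_1,\f{p})$. The conductor of $\chi_{\f{p}}$ is $\f{mp}$, where $\f{m}$ is the product of the primes at which $\eta_1$ ramifies.

Suppose next that $\bar\rho_{\pi_1}$ is non-trivial. Apply Theorem \ref{structure} to $\pi_1$ and $(S_0,1)$, and then to $\pi_2$ and the resulting datum. We get data $(S_i,\eta_i)$ and non-zero functions $\Phi_i=\varphi_i\circ t_i$ supported on $C(\eta_i)$, with $C(\eta_2)\subset C(\eta_1)$. Let $G$ be a finite quotient of $G_F$ through which $t_1$ and $t_2$ factor, and choose $x\in G$ with $\Phi_2(x)\neq0$. Any lift of $x$ lies in $C(\eta_1)$, so $\Phi_1$ does not vanish identically on $xG^2$.

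Since $w_{t_1}+w_{t_2}\leq2/3$, the subgroup $N$ of Lemma \ref{domain} contains all elements of odd order. As $\bar t_1\neq0$ and $t_1(y^2)=t_1(y)^2$, one of them has non-zero trace under $t_1$. By Lemma \ref{squares}, $\Phi_1$ does not vanish identically on $xN$. Lemma \ref{domain} now provides an element of $G$ at which $\Phi_1$ and $\Phi_2$ are both non-zero. We take for $\mathcal{P}$ the primes outside $S_2$ whose Frobenius is conjugate to it, and put $\chi_{\f{p}}=\chi(\eta_2,\f{p})$. This character has conductor $\f{p}$. By symmetry the last assertion of the theorem follows too.
\end{proof}

\begin{cor}
Let $\pi$ be holomorphic, and let $E/F$ be a quadratic extension with character $\chi_E$. Assume that $\pi\otimes\chi_0$ and $\pi\otimes\chi_0\chi_E$ both have root number $1$ for some quadratic character $\chi_0$. Then the base change $\pi_E$ satisfies $L(1/2,\pi_E\otimes(\chi\circ N_{E/F}))\neq0$ for infinitely many quadratic characters $\chi$ of $F$.
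\end{cor}

\begin{proof}
Apply Theorem \ref{main} to $\pi$ and $\pi\otimes\chi_E$.
\end{proof}

\section{Non-vanishing results for an arbitrary number of forms}\label{sec:many}

Let $\pi_1,\ldots,\pi_r$ be holomorphic representations, $r\geq2$, and put $\bar\rho_i=\bar\rho_{\pi_i}$. The isomorphism $\iota$ may be chosen separately for each $i$. Let $\Gamma$ be the image of $G_F$ under $\bar\rho_1\times\cdots\times\bar\rho_r$. For $y\in\Gamma$ of odd order we put
\[
w(y)=\sum_{j:\ \bar\rho_j(y)\neq1}\frac{1}{\text{order of }\bar\rho_j(y)} .
\]

\medskip
\noindent\textbf{Property L.} The family $\pi_1,\ldots,\pi_r$ has Property L if for every $i\geq3$ there is an element $y\in\Gamma$ of odd order with $\bar\rho_i(y)\neq1$ and $w(y)<1$.

\medskip
\noindent\textbf{Examples of families with Property L:}
\begin{enumerate}
\item For each $i\geq3$ the order of $\bar\rho_i(G_F)$ is divisible by a prime $l_i>r$. One takes for $y$ a suitable element of $l_i$-power order. Here $\pi_1$ and $\pi_2$ are arbitrary, and the $\bar\rho_i$ need not be distinct.
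\item Let $K_j$ be the field cut out by $\bar\rho_j$. For each $i\geq3$ the degree of $K_1\cdots K_r$ over the compositum of the $K_j$ with $j\neq i$ is not a power of $2$. One then finds $y$ which is non-trivial in the $i$-th component only. This applies, for example, to two arbitrary modular elliptic curves together with any number of modular elliptic curves without $F$-rational $2$-torsion, provided that $K_1K_2,K_3,\ldots,K_r$ are linearly disjoint over $F$.
\end{enumerate}

\begin{thm}\label{main2}
Let $\pi_1,\ldots,\pi_r$ be holomorphic cuspidal representations of $\PGL_2(\A)$ with Property L. Let $T$ be a finite set of places, and let $\chi_0$ be a quadratic character with $\epsilon(1/2,\pi_i\otimes\chi_0)=1$ for all $i$. Then there are a square-free ideal $\f{m}$, a set $\mathcal{P}$ of primes of positive density, and for each $\f{p}\in\mathcal{P}$ a quadratic character $\chi_{\f{p}}$ of conductor $\f{mp}$, trivial at all places of $T$, such that
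\[
\prod_{i=1}^rL(1/2,\pi_i\otimes\chi_0\chi_{\f{p}})\neq0 .
\]
\end{thm}

\begin{proof}
As before we assume that $\chi_0=1$ and $S_0\supset T$. Take $(S_1,\eta_1)$ from Proposition \ref{family} for $\pi_1$. Apply Theorem \ref{structure} to $\pi_3,\ldots,\pi_r$ and last to $\pi_2$, each time refining the previous datum. For $i\geq2$ this gives data $(S_i,\eta_i)$, trace algebras $(A_i,t_i)$, and non-zero coefficients $\Phi_i$ supported on $C(\eta_i)$, with
\[
C(\eta_2)\subset C(\eta_r)\subset\cdots\subset C(\eta_3)\subset C(\eta_1).
\]
If $\bar\rho_1$ is non-trivial, let $t_1=\Phi_1$ be the square root of $\tr\bar\rho_1$. This is a trace with values in a finite field. Its support is $\Sigma(\pi_1)$, which meets $C(\eta_1)$. If $\bar\rho_1$ is trivial, the index $1$ is to be omitted in the next two paragraphs.

Let $G$ be a finite quotient of $G_F$ through which all the $t_i$ and $\bar\rho_i$ factor. The argument in the second case of the proof of Theorem \ref{main} applies to $\Phi_1$ and $\Phi_2$, and gives $x\in G$ at which both are non-zero. Since $\Phi_2(x)\neq0$, any lift of $x$ lies in $C(\eta_2)$, and hence in every $C(\eta_i)$. So for $i\geq3$ the function $\Phi_i$ does not vanish identically on $xG^2$.

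Let $y\in G$ have odd order. By Theorem \ref{structure}(a), the eigenvalues of $\bar\rho_j(y)$ are the squares of the roots of $X^2+t_j(y)X+1$. It follows that $\sum_jw_{t_j}(y)=w(y)$. Let $N$ be the subgroup attached to $t_1,\ldots,t_r$ in Lemma \ref{domain}. Elements of odd order in $\Gamma$ lift to elements of odd order in $G$. By Property L, for each $i\geq3$ the group $N$ therefore contains an element $y$ of odd order with $t_i(y)\neq0$. Lemma \ref{squares} shows that $\Phi_i$ does not vanish identically on $xN$. The same is true of $\Phi_1$ and $\Phi_2$, by the choice of $x$. By Lemma \ref{domain} there is $x'\in xN$ at which all the $\Phi_i$ are non-zero.

Let $\mathcal{P}$ consist of the primes outside $S_2$ whose Frobenius in $G$ is conjugate to $x'$. For $\f{p}\in\mathcal{P}$ the characters $\chi(\eta_i,\f{p})$ all coincide, and we let $\chi_{\f{p}}$ be this character. The central value of $\pi_i\otimes\chi_{\f{p}}$ is non-zero by Theorem \ref{structure}(b) if $i\geq2$, and by Proposition \ref{family} if $i=1$.
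\end{proof}

A modular elliptic curve over $F$ without complex multiplication has finite Mordell--Weil group if its central $L$-value is non-zero \cite{Lo,Ne}. We therefore obtain the following.

\begin{cor}
Let $E_1,\ldots,E_r$ be modular elliptic curves over $F$ without complex multiplication, which have root number $1$ after some common quadratic twist. If $r=2$, or if Property L holds, then there are infinitely many quadratic characters $\chi$ such that the groups $E_1^\chi(F),\ldots,E_r^\chi(F)$ are all finite.
\end{cor}

\begin{rem}
Our method sees a Fourier coefficient only when it has the least $2$-adic valuation in its congruence class. Three $\FF_2$-valued functions $\Phi$, $\Phi'$ and $\Phi+\Phi'$ are never simultaneously non-zero, so the inequality in Lemma \ref{domain} cannot simply be dropped. We expect that removing Property L will require information modulo higher powers of $2$.
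\end{rem}

\end{document}
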